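\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathbb{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\La}{\Lambda}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{Def}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\begin{document}
\title[The KPZ relation on the square lattice]{The KPZ relation for first-passage percolation on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The KPZ relation $\chi=2\xi-1$ links the fluctuations of first passage times to the wandering of geodesics. On the lattice it has been derived from unproven hypotheses. We prove it on $\Z^2$ without such hypotheses, for a class of edge distributions containing the exponential and uniform ones. It holds at all large scales, up to logarithmic factors, in a set of directions that meets every non-straight arc of the boundary of the limit shape. We also show that $\xi\ge 3/5$ in almost every direction of the plane. In every dimension and every direction, we show that the standard deviation, the exponential tails and the non-random fluctuation have the same exponent.
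\end{abstract}
\maketitle

\section{Introduction}
First-passage percolation is the random metric on $\Z^d$ obtained by giving independent lengths to the edges; see \cite{50} for a survey. Some qualitative facts about its geodesics hold in great generality. For instance, Nakajima \cite{Nak} showed that the number of infinite geodesics from a vertex is deterministic. The quantitative theory \cite{New95,Ale23} rests on two hypotheses: that the limit shape has quadratic curvature, and that passage times are concentrated on the scale of their standard deviation. In the plane with exponential weights, a recent preprint \cite{OAI} shows that the shape is strictly convex and differentiable (see also \cite{JRS}). These properties do not determine the order of the curvature.

A central quantitative prediction is the following. If the passage time to distance $n$ fluctuates by $n^\chi$ and the geodesic deviates from a straight line by $n^\xi$, then $\chi=2\xi-1$. Newman and Piza \cite{NP95} proved one inequality, with a concentration exponent in place of $\chi$. Chatterjee \cite{Cha13} proved the relation assuming that the exponents defined by moments agree with those defined by exponential tails and do not depend on the direction. Auffinger and Damron \cite{AD14} simplified his proof. Basu, Sidoravicius and Sly \cite{BSS} proved the concentration hypothesis and the relation for rotationally invariant planar models, where the shape is a disc; see also \cite{BSS26,ABR}. We know of no earlier unconditional proof on the lattice.

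Here we construct directions of $\Z^2$ in which both hypotheses and the relation hold up to logarithmic factors. At the level of exponents, we prove the concentration hypothesis in all directions and dimensions.

\subsection{Setting}
Let $d\ge2$. The nearest-neighbour edges of $\Z^d$ carry independent non-negative weights $\tau_e$ with a common continuous distribution $F$ of finite mean. The time of a path is the sum of its weights. The first passage time $T(x,y)$ is the least time of a path from $x$ to $y$, and $\OO(x,y)$ is the almost surely unique optimal path. Points of $\R^d$ are rounded down coordinatewise when used as endpoints. The time constant $\mu(x)=\lim_n\E T(0,nx)/n$ is a norm, and $\{\mu\le 1\}$ is the limit shape. Put
$$\sigma(x)=\sqrt{\operatorname{Var}T(0,x)},\qquad A(x)=\E T(0,x)-\mu(x),\qquad W(x)=\max_{y\in\OO(0,x)}\operatorname{dist}(y,\R x).$$
A \emph{direction} is a vector $v$ with $\mu(v)=1$. We define $\chi(v)$, $\gamma(v)$ and $\xi(v)$ as $\limsup_{n}\log(1+q_n)/\log n$, where $q_n$ is respectively $\sigma(nv)$, $|A(nv)|$ and the smallest median of $W(nv)$. The curvature at $v$ is measured by
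$$\kappa_v(w)=\mu(v+w)+\mu(v-w)-2,\qquad w\perp v.$$

\subsection{Main results}
\begin{Def}
We call $F$ {\em regular} if it is the law of $\psi(Z)$, where $Z$ is standard Gaussian and $\psi:\R\to(0,\infty)$ is a $C^2$ function with $\psi'>0$ and $\sup\psi''<\infty$.
\end{Def}
If $\Phi$ is the Gaussian distribution function, the choices $\psi=-\log(1-\Phi)$ and $\psi=\Phi$ show that the exponential and uniform distributions are regular.

\begin{thm}\label{plane}
Let $d=2$ and let $F$ be regular. Every open arc of $\{\mu=1\}$ that is not a line segment contains a direction $v$ with
$$\chi(v)=2\xi(v)-1.$$
More precisely, there is $C<\infty$ such that the following hold for all large $n$.
\begin{enumerate}
\item With probability at least $1-C/\log n$,
$$(\log n)^{-C}\sqrt{n\,\sigma(nv)}\le W(nv)\le(\log n)^{C}\sqrt{n\,\sigma(nv)}.$$
\item We have $(\log n)^{-C}\sigma(nv)\le A(nv)\le(\log n)^C\sigma(nv)$, and for $\lambda\ge1$,
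$$\P\big(|T(0,nv)-n|>\lambda(\log n)^C\sigma(nv)\big)\le e^{-\lambda}.$$
\item The norm $\mu$ has a derivative $\ell$ at $v$, and for $w\perp v$ with $|w|=1/n$,
$$(\log n)^{-C}|w|^2\le\mu(v+w)-\ell(v+w)\le(\log n)^{C}|w|^2.$$
\item We have $\sigma(nv)\ge n^{1/5}(\log n)^{-C}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{general}
Let $d\ge2$ and let $F$ be regular. Every direction $v$ satisfies the following.
\begin{enumerate}
\item $\gamma(v)=\chi(v)$, and $\limsup_n\E\exp(|T(0,nv)-n|/n^{\chi'})<\infty$ for all $\chi'>\chi(v)$.
\item If $\liminf_{w\to0}\kappa_v(w)/|w|^2>0$, then $\chi(v)\ge2\xi(v)-1$.
\item If $\limsup_{w\to0}\kappa_v(w)/|w|^2<\infty$, and $d=2$ or $\chi(v)>0$, then $\chi(v)\le2\xi(v)-1$.
\end{enumerate}
Moreover, if $d=2$, then $\xi(v)\ge3/5$ for Lebesgue almost every direction $v$.
\end{thm}

\begin{remark}
The directions of Theorem~\ref{plane} always exist, since a closed curve is not straight. They are dense if the shape is strictly convex, which by \cite{OAI} is the case for exponential weights. Our proofs do not use \cite{OAI}. We do not show that these directions have positive measure or include the axes, and we do not determine the exponents.
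\end{remark}

\begin{remark}
In directions of curvature, \cite{NP95} gives $\chi\ge1/8$. Licea, Newman and Piza \cite{LNP} obtained the planar bound $1/3$ for point-to-point wandering, and $3/5$ for a differently defined exponent. Inequalities between $\gamma$ and $\chi$ under concentration hypotheses appear in \cite{Ale97,ADH15}.
\end{remark}

\subsection{Notation and terminology}
We use the following conventions and standard facts.
\begin{itemize}
\item $|\cdot|$ is the Euclidean norm. Constants $c,C>0$ may change from line to line. They depend only on $d$, $\psi$ and the objects $v,\ell,a$ fixed below.
\item After multiplying the weights by a constant, we assume $\psi''\le1$.
\item The \emph{lens} of $x$ at level $t$ is
$$\LL(x,t)=\{y\in\R^d\mid\mu(y)+\mu(x-y)\le\mu(x)+t\}.$$
It is convex and symmetric about $x/2$. We have $\LL(Kx,Kt)=K\LL(x,t)$, and $\LL(Kx,t)$ increases with $K$.
\item (Harris) Two increasing, or two decreasing, functions of the weights are positively correlated.
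\item (BK, see \cite{BK85} and \cite[Section 4]{Kes86}) The probability that given decreasing events are realized by edge-disjoint paths is at most the product of their probabilities. The least total time of edge-disjoint paths from $x_i$ to $y_i$, $i\le j$, stochastically dominates the sum of independent copies of the $T(x_i,y_i)$.
\item (Bou\'e--Dupuis \cite{BD98}) Let $B$ be the position at time $1$ of a Brownian motion in $\R^N$. A \emph{drift} is a progressively measurable process $u$ with $\E\|u\|^2<\infty$, where $\|u\|^2=\int_0^1|u_r|^2dr$. We write $U=\int_0^1u_r\,dr$, so that $|U|\le\|u\|$. For bounded measurable $g$,
\begin{equation}\label{BD}
\log\E e^{g(B)}=\sup_u\E\big[g(B+U)-\tfrac12\|u\|^2\big].
\end{equation}
In particular the law of $B+U$ has relative entropy at most $\frac12\E\|u\|^2$ with respect to that of $B$. By Pinsker's inequality, their total variation distance is at most $\frac12(\E\|u\|^2)^{1/2}$.
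\item We write $\tau_e=\psi(Z_e)$. A function $Y$ on $\R^N$ is \emph{semiconcave} if $Y(z)-|z|^2/2$ is concave. The time of a self-avoiding path is semiconcave in $(Z_e)$. Hence so is the minimum of a constant and finitely many such times.
\end{itemize}

\section{Proof}
\subsection{Heuristic}
This subsection is only a guide to the proof. We measure fluctuations by a scale $S(n)$ defined through the lower large deviations of $T$. Convexity gives all the upper bounds in terms of $S(n)$. The task is to show that $S(n)$ describes typical events as well as rare ones.

Let $\ell\le\mu$ be linear with $\ell(v)=1$, and say that a path \emph{gains} the amount by which $\ell$ of its displacement exceeds its time. No route between fixed endpoints gains on average. Yet paths gaining about $S(n)$ occur in regions of length about $n$. If some displacement of length $n$ were nearly free, we could repeat it until we found such a path, and gain on average. So every such displacement has a chance to lose about $S(n)$. Harris's inequality turns these losses into a barrier. A small multiple of the drift that creates the barrier shifts $T$ and hardly changes its law. This gives the lower bounds.

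Two difficulties remain. First, reaching a gaining path must be cheap, so $S$ must be much smaller at shorter lengths. We therefore work at record scales, as in \cite{BSS}, and show that in the plane each record is soon followed by another. Second, that step needs information on the shape. A bisection argument gives a direction at which, on each scale, the shape is at least quadratic on one side and at most quadratic on one side. This suffices to propagate records. The absence of free displacements then forces both sides to be quadratic.

\subsection{The annealed scale}
For $\theta>0$ and $x\in\Z^d$, put
$$b_\theta(x)=-\theta^{-1}\log\E e^{-\theta T(0,x)},\qquad\delta_\theta(x)=\E T(0,x)-b_\theta(x).$$
By Harris's inequality $b_\theta$ is subadditive. Hence $\mu_\theta(x)=\lim_nb_\theta(nx)/n$ exists, is at most $b_\theta(x)$, and extends to a seminorm on $\R^d$. Set $\Delta_\theta=\mu-\mu_\theta$. By Jensen's inequality, $\delta_\theta$ and $\Delta_\theta$ are non-negative and non-decreasing in $\theta$. Markov's inequality gives
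\begin{equation}\label{lower}
\P\big(T(0,x)\le\mu_\theta(x)-\lambda/\theta\big)\le e^{-\lambda}.
\end{equation}
The next two lemmas are proved in the Appendix.

\begin{lem}\label{convex}
If $\theta\le\theta'\le1$, then $\delta_\theta\le(2\theta/\theta')\delta_{\theta'}$. If $\theta\le1/4$, then
$$\log\E e^{\theta(T(0,x)-\E T(0,x))}\le\theta\,\delta_{2\theta}(x).$$
\end{lem}
Since $\delta_\theta(nx)/n\to\Delta_\theta(x)$, it follows that
\begin{equation}\label{amp}
\Delta_\theta\le(2\theta/\theta')\Delta_{\theta'}\qquad(\theta\le\theta'\le1).
\end{equation}

\begin{lem}\label{halving}
If $\theta\le1/4$, then $b_\theta(x)\le\mu_\theta(x)+C\theta^{-1}\log(2+|x|)$.
\end{lem}

\begin{lem}\label{conc}
Let $x\in\Z^d$. For $\theta\le1/4$ and $t\ge0$,
\begin{equation}\label{exit}
\E\big[e^{-\theta(T(0,x)-\mu(x))};\,\OO(0,x)\not\subset\LL(x,t)\big]\le C(1+|x|+t)^de^{-\theta(t-\Delta_{4\theta}(x))/2}.
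\end{equation}
For $\theta\le1$, $\lambda\ge0$ and $t\ge C\Delta_\theta(x)+C\theta^{-1}(\lambda+\log(1+|x|+\theta^{-1}))$,
\begin{equation}\label{tail}
\P\big(|T(0,x)-\mu(x)|>t\ \text{ or }\ \OO(0,x)\not\subset\LL(x,t)\big)\le e^{-\lambda}.
\end{equation}
\end{lem}
\begin{proof}
By \eqref{amp}, $\mu_\theta\ge(\mu+\mu_{4\theta})/2$. So for $y\notin\LL(x,t)$,
$$\mu_\theta(y)+\mu_\theta(x-y)\ge\tfrac12\big(\mu(x)+t+\mu_{4\theta}(x)\big)=\mu(x)+\tfrac12\big(t-\Delta_{4\theta}(x)\big).$$
Split the optimal path at its first vertex $y$ outside the lens, apply BK and sum over $y$. This gives \eqref{exit}.

Now let $\theta\le1$. Lemmas~\ref{halving} and~\ref{convex} give
$$A(x)-C\theta^{-1}\log(2+|x|)\le\delta_{\theta/4}(x)\le\tfrac12\delta_\theta(x)\le\tfrac12\big(A(x)+\Delta_\theta(x)\big).$$
Hence $A(x)$ and $\delta_\theta(x)$ are at most $2\Delta_\theta(x)+C\theta^{-1}\log(2+|x|)$. By \eqref{lower} and the second part of Lemma~\ref{convex} at $\theta/4$, we get $\P(|T(0,x)-\mu(x)|>t/4)\le e^{-\lambda}/2$. By \eqref{exit} at $\theta/4$, the probability that $T(0,x)\le\mu(x)+t/4$ and the optimal path leaves the lens is at most
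$$C(1+|x|+t)^de^{-\theta t/16+\theta\Delta_\theta(x)/8}\le e^{-\lambda}/2.\qedhere$$
\end{proof}

Fix a direction $v$ and a linear functional $\ell\le\mu$ with $\ell(v)=1$. Put
$$h=\mu-\ell,\qquad X(x,y)=T(x,y)-\ell(y-x),\qquad\rho(y)=\E\max\{X(0,y),0\}.$$
The function $h$ is non-negative, convex and positively homogeneous. On $\Z^d$, $X$ satisfies the triangle inequality, $\E X\ge0$, and $\rho$ is subadditive. The \emph{gain} of a path from $x$ to $y$ is $\ell(y-x)$ minus its time. For $s\ge1$ and real $n\ge2$, define
$$f(\theta)=\max_{\mu(u)=1}\big(\ell(u)-\mu_\theta(u)\big),\qquad L(s)=\frac{s}{f(1/s)},\qquad S(n)=\min\{s\ge1\mid L(s)\ge n\}.$$
The function $f$ is non-decreasing with values in $[0,1]$, and $\theta f(\theta)$ is convex by H\"older's inequality. So $L:[1,\infty)\to[1,\infty]$ is continuous and non-decreasing. Since $\ell-\mu_\theta=\Delta_\theta-h$, \eqref{amp} gives $f(\theta/K)\le2f(\theta)/K$ for $K\ge1$ and $\theta\le1$. Thus
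\begin{equation}\label{growth}
L(Ks)\ge K^2L(s)/2,\qquad L(s)\ge s^2/2,\qquad S(n)\le\sqrt{2n}.
\end{equation}
By the definition of $f$,
\begin{equation}\label{harnack}
\Delta_{1/s}(y)\le h(y)+s\mu(y)/L(s).
\end{equation}
Taking $\theta=1/S(n)$ in \eqref{tail}, we obtain, for $t\ge CS(n)(\lambda+\log n)$,
\begin{equation}\label{upper}
\P\big(|T(0,nv)-n|>t\ \text{ or }\ \OO(0,nv)\not\subset\LL(nv,t)\big)\le e^{-\lambda}.
\end{equation}
In particular, $\sigma(nv)$ and $|A(nv)|$ are at most $CS(n)\log n$.

\begin{lem}\label{width}
Let $w\perp v$ and $t\le n$. Then $nv/2+w\in\LL(nv,t)$ if and only if $\kappa_v(2w/n)\le2t/n$. If $rv+w\in\LL(nv,t)$, then $|r|\le Cn$ and $\kappa_v(cw/n)\le2t/n$.
\end{lem}
\begin{proof}
The first claim is the definition of the lens. In the second, $\mu(rv+w)\le2n$ gives $|r|\le Cn$. So $nv/2+w/(2C+2)$ is a convex combination of $rv+w$, $0$ and $nv$, and the first claim applies to it.
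\end{proof}

\subsection{Lower bounds at good scales}
Fix $a>2$.
\begin{Def}
A number $s\ge1$ is {\em good} if $L(s)\le s^a$ and $L(r)\ge(r/s)^aL(s)$ for all $r\in[1,s]$.
\end{Def}
Throughout this subsection $s$ is good, and we write
$$L=L(s),\qquad\La=\log s,\qquad\CC=\{y\in\R^d\mid h(y)\le s,\ \mu(y)\le L\}.$$
Exponents denoted by $k,k',k_0,\dots$ are positive and independent of $s$. Each statement holds for $s$ large enough in terms of these exponents. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $e^{-c\La^2}$. We freely intersect polynomially many, in $s$, such events.

The convex body $\CC$ contains a ball of radius $cs$ around $0$. By John's ellipsoid theorem, if $s^{-1/2}\le\e\le1\le K$, then any translate of $K\CC$ is covered by $(CK/\e)^d$ lattice translates of $\e\CC$. The same is true with $-\e\CC$ in place of $\e\CC$.

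\begin{lem}\label{connect}
Let $y\in\Z^d$.
\begin{enumerate}
\item If $y\in\e\CC$ and $s^{-1/2}\le\e\le1$, then $\rho(y)\le\La^3\e^{1/a}s$, and $|X(0,y)|\le\La^3\e^{1/a}s$ w.o.p.
\item If $\ell(y)\le2L$ and $y\notin\La^3\CC$, then $X(0,y)\ge s$ w.o.p.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $r=\e^{1/a}s$. Then $L(r)\ge\e L$ and $h(y)\le r$, so \eqref{harnack} gives $\Delta_{1/r}(y)\le2r$. Apply \eqref{tail} with $\theta=1/r$.

(ii) Here $\mu(y)\le2L+h(y)$, so $h(y)>\La^3s$. By \eqref{lower} with $\theta=1/(4s)$, together with \eqref{amp} and \eqref{harnack}, w.o.p.
$$X(0,y)\ge h(y)-\tfrac12\Delta_{1/s}(y)-4\La^2s\ge\tfrac13h(y)-5\La^2s\ge s.\qedhere$$
\end{proof}

The next lemma turns a rare gain into a lower bound on an expected loss.

\begin{lem}\label{key}
For every $k$ there is $k'$ with the following property. Suppose that $x\in\La^k\CC\cap\Z^d$ and $r\in[\La^{-k}s,s]$ satisfy
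$$\ell(x)-\mu_{1/r}(x)\ge\La^2r.$$
Let $Q=\LL(x,\La^{k(a+1)+3}s)$. Then $\rho(y)\ge\La^{-k'}s$ for every $y\in\Z^d\setminus(Q-Q)$.
\end{lem}
\begin{proof}
\underline{Step 1}: $Q$ contains a path of gain at least $r$ with probability at least $e^{-3}$.

By Lemma~\ref{halving}, $\E e^{-X(0,x)/r}\ge e^{\La^2-C\La}$. By \eqref{harnack} and goodness, $\Delta_{4/r}(x)\le C\La^{k(a+1)}s$. So by \eqref{exit}, optimal paths leaving $Q$ contribute at most $1$ to this expectation. Let $\Gamma\ge0$ be the largest gain of a self-avoiding path in $Q$. Then
\begin{equation}\label{bigmoment}
\E e^{\Gamma/r}\ge e^{\La^2/2}.
\end{equation}
One edge gains at most $C\le r$. Hence a path of gain at least $2jr$ contains $j$ edge-disjoint subpaths, each of gain at least $r$. By BK, $\P(\Gamma\ge2jr)\le\P(\Gamma\ge r)^j$. If $\P(\Gamma\ge r)<e^{-3}$, this bounds $\E e^{\Gamma/r}$ by an absolute constant, contrary to \eqref{bigmoment}.

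\underline{Step 2}: We fix the endpoints of this path.

Let $\e=\La^{-a(k+4)}$, so that $\La^3\e^{1/a}s\le r/4$. Since $Q\subset2\La^{k(a+1)+3}\CC$, we can cover $Q$ by lattice translates of $\e\CC$, and by lattice translates of $-\e\CC$, whose number is at most a power of $\La$. So there are $p,q\in\Z^d$ and an exponent $k''$, depending only on $k$, such that
$$\mathcal G=\{\text{some path in $Q$ from $p+\e\CC$ to $q-\e\CC$ has gain at least }r\}$$
has probability at least $\La^{-k''}$.

\underline{Step 3}: We repeat the displacement $y$ until a gain appears.

Let $J=\lceil\La^{k''+2}\rceil$. The set $Q-Q$ is convex and symmetric, so the sets $Q+jy$ are disjoint. Thus the translates of $\mathcal G$ by $jy$, $0\le j\le J$, are independent, and w.o.p.\ one of them occurs. By Lemma~\ref{connect}(i), w.o.p.
$$X_*:=\min_{0\le j\le J}X(p+jy,q+jy)\le-r/2.$$
Also $X_*\le X(p,q)$ and $\E X(p,q)^2\le s^C$. Hence $\E X_*\le-r/3$.

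For each $j$, one can go from $p$ to $q+Jy$ by $j$ displacements $y$, one displacement $q-p$, and $J-j$ displacements $y$. Use the minimizing $j$, and bound the cost of the displacements $y$ by the sum of the positive parts over all $2J$ possible ones. This gives
$$0\le\E X(p,q+Jy)\le2J\rho(y)-r/3.\qedhere$$
\end{proof}

\begin{prop}\label{nofree}
There is $k$ such that
\begin{enumerate}
\item $\rho(y)\ge\La^{-k}s$ for all $y\in\Z^d$ with $\mu(y)\ge L/2$;
\item $\La^{-k}\CC\subset\LL(Lv,\La^ks)-\LL(Lv,\La^ks)$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $u$ attain the maximum in $f(1/s)=s/L$. By \eqref{amp},
$$h(u)\le\Delta_{1/s}(u)\le\tfrac12\Delta_{4/s}(u)\le\tfrac12\big(h(u)+f(4/s)\big).$$
So $h(u)\le f(4/s)\le4^as/L$. Therefore Lemma~\ref{key} applies with $k=3$, $r=s$ and $x=\lfloor2\La^2Lu\rfloor$. Its lens $Q$ has diameter at most $C\La^2L$. If $\mu(y)\ge L/2$ and $m=\lceil\La^3\rceil$, then $my\notin Q-Q$. Now use $\rho(y)\ge\rho(my)/m$.

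(ii) Take $k$ from (i), $r=\La^{-k-3}s$ and $x=\lfloor Lv\rfloor$. By (i) and \eqref{tail},
$$\La^3r\le\rho(x)\le C\Delta_{1/r}(x)+C\La r.$$
As $h(x)\le C$, Lemma~\ref{key} applies to $x$ and $r$. It shows that $\rho\ge\La^{-k'}s$ outside $Q-Q$. By Lemma~\ref{connect}(i), all lattice points of $\e\CC$ then lie in $Q-Q$, where $\e=\La^{-a(k'+4)}$. Their convex hull contains $\frac\e2\CC$. The claim follows on increasing $k$.
\end{proof}

We next build the barrier. Deducing anti-concentration from a coupling of two nearby laws follows \cite{Cha19}.

\begin{prop}\label{anti}
There is $k_0$ such that the following holds for every $k$. Let $n=ML$ with $\La^{k_0}\le M\le\La^k$, and let $t=\La^3S(n)$. Let $N$ be the least number of translates of $\CC$ that cover $\LL(nv,t)$. Then $N\le(CM)^d$, and for every interval $I$,
$$\P(T(0,nv)\in I)\le\La^{k_0}\frac{\sqrt N\,|I|}{Ms}+s^{-1/2}.$$
\end{prop}
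\begin{proof}
Write $R=\LL(nv,t)$. By \eqref{growth}, $t\le\La^3\sqrt{2M}\,s$. Hence $R\subset2M\CC$, which bounds $N$. Let $\eta s$ be the lower bound in Proposition~\ref{nofree}(i), and put $G=\eta Ms/5$. If $k_0$ is large, then $t\le G/4$. Let $Y$ be the minimum of $n+G$ and the times of all self-avoiding paths in $R$ from $0$ to $\lfloor nv\rfloor$. It is bounded and semiconcave. By \eqref{upper}, w.o.p.
\begin{equation}\label{YT}
Y=T(0,nv)\le n+G/4.
\end{equation}

\underline{Step 1}: $\P(Y=n+G)\ge e^{-H}$, where $H=\La^CN$ and $C$ does not depend on $k_0$ or $k$.

Define $\e$ by $\La^3\e^{1/a}=\eta/8$. Cover $R$ by at most $\La^CN$ sets $p+\e\CC$ with $p\in\Z^d$. For each $p$, cover $p+2\La^3\CC$ by at most $\La^C$ sets $q-\e\CC$ that meet it, with $q\in\Z^d$. Keep the pairs $(p,q)$ with $\ell(q-p)\ge L/2$. For such a pair, $\rho(q-p)\ge\eta s$ and $\E X(p,q)^2\le s^C$. The Paley--Zygmund inequality gives $\P(X(p,q)\ge\eta s/2)\ge s^{-C}$. By Lemma~\ref{connect}(i) and the triangle inequality, the event
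$$\mathcal A_{p,q}=\{X(y,y')\ge\eta s/4\text{ for all vertices }y\in p+\e\CC,\ y'\in q-\e\CC\}$$
has probability at least $s^{-C}/2$. By Lemma~\ref{connect}(ii), the following event holds w.o.p.:
$$\mathcal A=\{X(y,y')\ge s\text{ for all vertices }y,y'\in R\text{ with }\ell(y'-y)\le2L,\ y'-y\notin\La^3\CC\}.$$
All these events are increasing, so their intersection has probability at least $e^{-H}$.

On the intersection, $X(y,y')\ge\eta s/4$ whenever $y,y'\in R$ and $3L/4\le\ell(y'-y)\le2L$. Any path in $R$ from $0$ to $\lfloor nv\rfloor$ splits into $\lfloor M\rfloor$ pieces with such increments of $\ell$. Its time is therefore at least $n+G$.

\underline{Step 2}: We use a small multiple of the drift that creates this event.

Realize the Gaussian variables of the edges in $R$ as the vector $B$. Apply \eqref{BD} to $g=-(H+1)s\mathbf 1_{\{Y<n+G\}}$. By Step 1, there is a drift with
$$\E\|u\|^2\le2(H+1),\qquad\P\big(Y(B+U)<n+G\big)\le1/s.$$
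As $H$ is at most a power of $\La$, we have $\P(|U|^2>G/2)\le s^{-3/4}$. For $\alpha\in(0,1]$, semiconcavity and \eqref{YT} give, with probability at least $1-2s^{-3/4}$,
$$Y(B+\alpha U)\ge(1-\alpha)Y(B)+\alpha Y(B+U)-\tfrac\alpha2|U|^2\ge Y(B)+\tfrac{\alpha}2G.$$
We may assume $I=[m,m']$ with $0<|I|\le G/3$, since the claim is trivial for longer intervals. Take $\alpha=3|I|/G$. The total variation bound following \eqref{BD} gives
\begin{align*}
\P(Y(B)\ge m)&\le\P\big(Y(B+\alpha U)>m'\big)+2s^{-3/4}\\
&\le\P(Y(B)>m')+\alpha\sqrt{H+1}+2s^{-3/4}.
\end{align*}
Together with \eqref{YT}, this proves the claim for $k_0$ large.
\end{proof}

Let $P=\LL(Lv,s)-Lv/2$. This symmetric convex body contains a ball of radius $cs$. Moreover, $|\ell|\le L$ on $P$ and $Lv/2+P\subset2\CC$. In the next proof we compare parallel tubes, an idea from \cite{Cha13,AD14}.

\begin{prop}\label{three}
There is $k_1$ such that for every $k$ there is $k'$ with the following properties.
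\begin{enumerate}
\item If $\La^{k_1}\le n/L\le\La^k$, then $\sigma(nv)\ge\La^{-k'}s$.
\item If $\La^{k_1}\le n/L\le\La^k$, then $\P(\OO(0,nv)\subset\R v+\La^{-k'}P)\le1/\La$.
\item If $\La^{k_1}\le L/n\le\La^k$, then $A(nv)\ge\La^{-k'}s$.
\end{enumerate}
\end{prop}
\begin{proof}
First let $\La^{k_0}\le n/L\le\La^k$ and $x=\lfloor nv\rfloor$. By Proposition~\ref{anti}, there is $\delta=\La^{-k''}s$ such that
\begin{equation}\label{small}
\sup_{q\in\R}\P(|T(0,x)-q|\le\delta)\le\La^{-2}.
\end{equation}
This gives (i).

Let $J=\lceil\La^4\rceil$. Choose $\e$, a negative power of $\La$, so that $\e_1=4J\e$ satisfies $\La^3(8\e_1)^{1/a}s\le\delta/4$. Let $V=\R v+\e P$, and let $T_0$ be the least time of a path in $V$ from $0$ to $x$. We claim that
\begin{equation}\label{tube}
\P\big(T_0\le T(0,x)+\delta\big)\le1/\La,
\end{equation}
which implies (ii).

Choose $z\in P$ on the boundary of $\R v+P$, and put $z_j=\lfloor3j\e z\rfloor$ for $0\le j\le J$. The tubes $V+z_j$ are disjoint. So the least times $T_j$ of paths in $V+z_j$ from $z_j$ to $x+z_j$ are independent and identically distributed. On such a path, let $y$ be the first vertex with $\ell(y)\ge3\e_1L$, and $y'$ the last vertex with $\ell(x-y')\ge3\e_1L$. The four vectors
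$$y,\qquad y-z_j,\qquad x-y',\qquad x+z_j-y'$$
lie in $\R v+\e_1P$, and $\ell$ maps them into $[2\e_1L,5\e_1L]$. Each therefore lies in $rv+\e_1P$ for some $r\in[\e_1L,6\e_1L]$, and hence in $8\e_1\CC$.

Replace the part of the path before $y$ by $\OO(0,y)$, and the part after $y'$ by $\OO(y',x)$. Lemma~\ref{connect}(i) shows that w.o.p.\ $T(0,x)\le T_j+\delta$ for all $j$. Choose $q$ with $\P(T_0<q)\le\La^{-2}\le\P(T_0\le q)$. Then w.o.p.\ $\min_jT_j\le q$, and so $T(0,x)\le q+\delta$. If in addition $q\le T_0\le T(0,x)+\delta$, then $|T(0,x)-q|\le\delta$. Thus \eqref{tube} follows from \eqref{small}.

For (iii), fix the $\e$ and $\delta$ obtained above with $k_0+1$ in place of $k$. Choose $k_1\ge k_0$ with $\La^{3-k_1/a}\le\e/2$. Let $\La^{k_1}\le L/n\le\La^k$. Goodness gives $S(n)\le\La^{-k_1/a}s$. So by \eqref{upper}, w.o.p.
$$\OO(0,nv)\subset\LL(nv,\La^3S(n))\subset\tfrac\e2\LL(Lv,s)\subset\R v+\tfrac\e2P.$$
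Let $m=\lceil\La^{k_0}L/n\rceil$. Join the points $i\lfloor nv\rfloor$, $0\le i\le m$, by optimal paths, and continue to $\lfloor mnv\rfloor$ along a fixed path of at most $Cm$ edges. The resulting path lies in $V$ w.o.p. Its time is at least $T(0,mnv)$, and by \eqref{tube} exceeds it by $\delta$ with probability at least $1/2$. Since $\E T(0,mnv)\ge mn-C$, taking expectations gives $mA(nv)+Cm\ge\delta/2$. This proves (iii).
\end{proof}

\subsection{Proof for general dimensions}
The planar assertions of Theorem~\ref{general} use the following form of an inequality from \cite{WA90,NP95}. A proof is included in the Appendix.

\begin{lem}\label{micro}
Let $d=2$, $w\ge1$ and $\P(W(nv)\le w)\ge1/2$. If $n$ is large, then $S(n)\log n\ge c\sqrt{n/w}$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{general}]
Take any $\ell$ as above, and let $\chi_*=\limsup_n\log S(n)/\log n$. By \eqref{upper}, $\chi(v)$ and $\gamma(v)$ are at most $\chi_*$, and the exponential moment bound holds for $\chi'>\chi_*$. This proves (i) if $\chi_*=0$.

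Suppose $\chi_*>0$, and take $a>b>1/\chi_*$. There are arbitrarily large $s_0$ with $L(s_0)\le s_0^b$. Let $s$ minimize $L(r)/r^a$ over $r\in[1,s_0]$. Then
$$\tfrac12s^{2-a}\le L(s)/s^a\le s_0^{b-a}\le s^{b-a}.$$
So $s$ is good, $L(s)\le s^b$, and $s\to\infty$ with $s_0$. By Proposition~\ref{three}, $\chi(v)$ and $\gamma(v)$ are at least $1/b$. Letting $b\downarrow1/\chi_*$ proves (i).

Under the hypothesis of (ii), Lemma~\ref{width} and \eqref{upper} give
\begin{equation}\label{Wupper}
\P\big(W(nv)>C\sqrt{nS(n)\log n}\big)\le1/n
\end{equation}
for large $n$. This proves (ii).

Under the curvature hypothesis of (iii), Lemma~\ref{width} shows that $P$ contains every $w\perp v$ with $|w|\le c\sqrt{Ls}$. If $\chi_*>0$, then Proposition~\ref{three}(ii), at the good scales just found, gives $\xi(v)\ge(1+1/b)/2$. This proves (iii) in that case.

If $d=2$, then Lemma~\ref{micro} gives $\xi(v)\ge1-2\chi(v)$ for every $v$, which covers $\chi_*=0$. By Alexandrov's theorem, $\mu$ is twice differentiable in almost every direction. In such a direction,
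$$\xi(v)\ge\max\Big\{1-2\chi(v),\ \frac{1+\chi(v)}2\Big\}\ge\frac35.\qedhere$$
\end{proof}

\subsection{Proof for dimension two}
Let $d=2$, and write $v^\perp$ for a Euclidean unit vector orthogonal to $v$. We begin by choosing the direction.

\begin{lem}\label{direction}
Every open arc of $\{\mu=1\}$ that is not a line segment contains a direction $v$, with a linear functional $\ell\le\mu$ satisfying $\ell(v)=1$, such that for $0<r\le1$,
\begin{equation}\label{oneside}
\min_\pm h(v\pm rv^\perp)\le Cr^2,\qquad\max_\pm h(v\pm rv^\perp)\ge cr^2.
\end{equation}
\end{lem}
\begin{proof}
Choose independent vectors $v_0,v_1$ such that the convex function $\phi(x)=\mu(v_0+xv_1)$ is not affine on $[0,1]$ and the corresponding directions lie in the arc. The graph of the subdifferential of $\phi$ is a curve $(x(t),p(t))$, parametrized by $t=x+p$. Both coordinates are continuous and non-decreasing. There is a compact interval $I_0$, with $x(I_0)\subset[0,1]$, over which $x$ increases by $\beta|I_0|$ and $p$ by $(1-\beta)|I_0|$, where $0<\beta<1$.

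Slide an interval of length $|I_0|/2$ from the left half of $I_0$ to the right half. By the intermediate value theorem, there is a position $I_1$ over which $x$ increases by exactly $\beta|I_1|$. Repeating this gives nested intervals $I_j$ shrinking to a point $t_*$. Put $x_*=x(t_*)$, $p_*=p(t_*)$ and
$$\tilde\phi(r)=\phi(x_*+r)-\phi(x_*)-p_*r\ge0.$$
On one side of $t_*$ in $I_j$, $x$ changes by at least $\beta|I_j|/2$ and $p$ by at most $|I_j|$. On one side, possibly the same, $p$ changes by at least $(1-\beta)|I_j|/2$ and $x$ by at most $|I_j|$. By convexity,
$$\min_\pm\tilde\phi(\pm\beta|I_j|/2)\le|I_j|^2,\qquad\max_\pm\tilde\phi(\pm2|I_j|)\ge\tfrac12(1-\beta)|I_j|^2.$$
As $\tilde\phi$ is monotone on each side of $0$, these quadratic bounds extend to all small $r$. Take $v=(v_0+x_*v_1)/\phi(x_*)$, and define $\ell$ by $\ell(v)=1$ and $\ell(v_1)=p_*$. The convex function $h=\mu-\ell$ has local minimum $0$ at $v$, so $\ell\le\mu$. Homogeneity of $h$ now gives \eqref{oneside}.
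\end{proof}

Fix such $v$ and $\ell$, and take $a=10$. By Lemma~\ref{width} and the second bound in \eqref{oneside}, for $t\le cn$,
\begin{equation}\label{box}
\LL(nv,t)\subset\{rv+wv^\perp\mid|r|\le Cn,\ |w|\le C\sqrt{nt}\}.
\end{equation}
In particular \eqref{Wupper} holds. By the first bound in \eqref{oneside}, at a good scale $\CC$ contains $0$, $Lv/2$ and one of the points $Lv/2\pm c\sqrt{Ls}\,v^\perp$. Hence
\begin{equation}\label{cell}
\CC\text{ contains a translate of }\{rv+wv^\perp\mid|r|\le cL,\ |w|\le c\sqrt{Ls}\}.
\end{equation}

\begin{prop}\label{dense}
We have $S(n)\ge cn^{1/5}/\log n$. Moreover, there are good scales $s_j\uparrow\infty$ with
$$s_{j+1}\le(\log s_j)^Cs_j,\qquad L(s_{j+1})\le(\log s_j)^CL(s_j).$$
\end{prop}
\begin{proof}
The first claim follows from Lemma~\ref{micro} and \eqref{Wupper}. It implies $L(r)/r^{10}\to0$. Minimizing this ratio over long intervals $[1,s_0]$ gives arbitrarily large good scales.

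Let $s$ be a large good scale. Put $M=\La^{30(k_0+3)}$, $n=ML$ and $t=\La^3S(n)$. By \eqref{box} and \eqref{cell}, the covering number in Proposition~\ref{anti} satisfies
$$N\le CM^{3/2}(t/s)^{1/2}.$$
The interval $[n-t,n+t]$ contains $T(0,nv)$ w.o.p. So that proposition gives
$$\tfrac12\le C\La^{k_0}M^{-1/4}(t/s)^{5/4}.$$
It follows that $S(n)\ge\La^{-k_0-3}M^{1/5}s=M^{1/6}s$, and hence $L(M^{1/7}s)<ML$.

Let $s'$ minimize $L(r)/r^{10}$ over $r\in[s,M^{1/7}s]$. Since $s$ is good, so is $s'$. Also $L\le L(s')\le ML$ and
$$L/(s')^{10}\le L(s')/(s')^{10}\le M^{-3/7}L/s^{10}.$$
Thus $s'\ge2s$. Iterating the passage from $s$ to $s'$ gives the sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{plane}]
We start with (iii). Let $s=s_j$ be large and put $w_j=\sqrt{s/L}$. Take $k$ from Proposition~\ref{nofree}. By part (ii) of that proposition and \eqref{cell}, the lens $\LL(Lv,\La^ks)$ contains a point at distance at least $c\La^{-k}\sqrt{Ls}$ from $\R v$. Lemma~\ref{width} gives $\kappa_v(c\La^{-k}w_jv^\perp)\le2\La^kw_j^2$. Since $\kappa_v$ is convex and vanishes at $0$,
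\begin{equation}\label{curvup}
h(v\pm\La^{-3k}w_jv^\perp)\le\kappa_v(\La^{-3k}w_jv^\perp)\le w_j^2.
\end{equation}
By the same inclusion and \eqref{box}, $\CC$ lies within distance $C\La^{3k/2}\sqrt{Ls}$ of $\R v$. So it contains neither of the points $\frac L2(v\pm\La^{2k}w_jv^\perp)$. Both points have $\mu\le L$, and therefore
\begin{equation}\label{curvlow}
h(v\pm\La^{2k}w_jv^\perp)\ge w_j^2.
\end{equation}
By Proposition~\ref{dense}, $w_{j+1}/w_j$ lies between $\La^{-C}$ and $\La^C$. Also $\log(1/w_j)$ is comparable to $\La$. As $r\mapsto h(v\pm rv^\perp)$ is non-decreasing, \eqref{curvup} and \eqref{curvlow} give the bounds in (iii). The upper bound shows that $\ell$ is the derivative of $\mu$ at $v$.

By Proposition~\ref{dense}, there is $k_2$ such that for every large $n$ we can choose $s=s_j$ with $\La^{k_1}\le n/L\le\La^{k_2}$. Then $\La$ is comparable to $\log n$, and $S(n)\le\La^{k_2}s$ by \eqref{growth}. By \eqref{curvup} and Lemma~\ref{width}, $P$ contains $\pm\frac12\La^{-3k}\sqrt{Ls}\,v^\perp$. Parts (i) and (ii) of Proposition~\ref{three} now give
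$$\sigma(nv)\ge\frac{S(n)}{(\log n)^{C}},\qquad\P\Big(W(nv)\le\frac{\sqrt{nS(n)}}{(\log n)^{C}}\Big)\le\frac C{\log n}.$$
We can also choose another $s=s_j$ with $\La^{k_1}\le L/n\le\La^{k_2}$. For it, $S(n)\le s$, so Proposition~\ref{three}(iii) gives $A(nv)\ge S(n)(\log n)^{-C}$.

The matching upper bounds are \eqref{upper} and \eqref{Wupper}. This proves (i) and (ii), and (iv) follows from Proposition~\ref{dense}. Finally, (i) implies $2\xi(v)=1+\chi(v)$.
\end{proof}

\section{Appendix}
\subsection{Proof of Lemma~\ref{convex}}
The lemma is a semiconcave variant of Chen's Gaussian convexity theorem \cite{Chen}. The use of stochastic control for such inequalities goes back to \cite{AC15}; see also \cite{AL}.

Let $Y$ be the minimum of $m$ and the passage time from $0$ to $x$ inside $[-m,m]^d$. It suffices to prove both inequalities for $Y$, since we can then let $m\to\infty$ by dominated convergence and Fatou's lemma. Write $\delta_\theta$ for the quantity associated with $Y$. By \eqref{BD},
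$$\delta_\theta=\sup_u\E\Big[Y(B)-Y(B+U)-\frac{\|u\|^2}{2\theta}\Big].$$
Put $K=\theta'/(2\theta)$. If $K\le1$, the first inequality follows from monotonicity in $\theta$. If $K>1$, semiconcavity gives
$$Y(B)-Y(B+KU)\ge K\big(Y(B)-Y(B+U)\big)-\tfrac12K^2|U|^2.$$
Use the drift $Ku$ in the formula for $\delta_{\theta'}$. As $K^2(1+1/\theta')\le K/\theta$, we get $\delta_{\theta'}\ge K\delta_\theta$.

Semiconcavity also gives $Y(B+U)-Y(B)\le Y(B)-Y(B-U)+|U|^2$. For $\theta\le1/4$ we have $1/(2\theta)-1\ge1/(4\theta)$. Hence
$$\frac1\theta\log\E e^{\theta(Y-\E Y)}=\sup_u\E\Big[Y(B+U)-Y(B)-\frac{\|u\|^2}{2\theta}\Big]\le\delta_{2\theta}.$$
\qed

\subsection{Proof of Lemma~\ref{halving}}
This is an annealed analogue of Alexander's bound \cite{Ale97}. We obtain it by halving a path, as Burago did for periodic metrics \cite{Bur}.

Since $b_\theta(x)\le C|x|$, we may assume $|x|\ge1/\theta$. Let $R=\lceil C_1|x|^2\rceil$ with $C_1$ large. By \eqref{amp}, $\mu_\theta\ge\mu/2$. So optimal paths that leave $[-R,R]^d$ contribute at most $CR^de^{-c\theta R}$ to $\E e^{-\theta T(0,2x)}$. This is less than half of the expectation, which is at least $e^{-C|x|}$.

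The Hobby--Rice theorem \cite{HR65} states that, given $d$ integrable functions on an interval, one can cut the interval into at most $d+1$ consecutive pieces so that each function has the same integral over the odd pieces as over the even ones. Apply it to the coordinates of the velocity of $\OO(0,2x)$, and move the cuts to vertices. The displacements of the odd pieces sum to a vector within distance $C$ of $x$, and so do those of the even pieces.

There are at most $(CR)^{d^2}$ choices of cut vertices in $[-R,R]^d$. For each choice apply BK to the pieces, and then the subadditivity of $b_\theta$ to each of the two groups. We obtain
$$\tfrac12e^{-\theta b_\theta(2x)}\le(CR)^{d^2}e^{-2\theta(b_\theta(x)-C)}.$$
Thus $b_\theta(x)\le\frac12b_\theta(2x)+C\theta^{-1}\log|x|$. Iterating along $2^jx$ proves the lemma. \qed

\subsection{Proof of Lemma~\ref{micro}}
Let $R$ be the set of edges within distance $w$ of $\R v$ and within distance $Cn$ of the origin. It has at most $Cnw$ elements. If $K$ is large, a union bound over self-avoiding paths shows that, with probability tending to $1$, at least half of the edges of $\OO(0,nv)$ have $|Z_e|\le K$. By the hypothesis and \eqref{upper}, with probability at least $2/5$ this path also lies in $R$.

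Subtract $\alpha=c(nw)^{-1/2}$ from every $Z_e$ with $e\in R$. For small $c$, this changes the law by at most $1/10$ in total variation. On the event above it lowers $T(0,nv)$ by at least $c\alpha n$, because $\psi'$ is bounded below on $[-K-1,K]$. By \eqref{upper}, with probability at least $4/5$ both the old and the new passage time are within $CS(n)\log n$ of $n$. The two events intersect, so $c\alpha n\le2CS(n)\log n$. \qed

\end{document}
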